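\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}{Question}
\newtheorem*{restateA}{Theorem~\ref{thm:algo}}
\newtheorem*{restateB}{Theorem~\ref{thm:hard}}
\newenvironment{claimproof}
  {\begin{proof}[Proof of the claim]\renewcommand{\qedsymbol}{$\triangleleft$}}
  {\end{proof}}

\DeclareMathOperator{\iocp}{iocp}
\DeclareMathOperator{\ocp}{ocp}
\DeclareMathOperator{\miss}{miss}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\dist}{dist}
\newcommand{\MIS}{\textsc{MIS}}
\newcommand{\MWIS}{\textsc{MWIS}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Q}{\mathbb{Q}}

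\title{Maximum Independent Set with few independent odd cycles:\\
quasipolynomial for small weights, NP-hard for large ones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The induced odd cycle packing number $\iocp(G)$ is the largest number of pairwise vertex-disjoint and non-adjacent odd cycles in~$G$.
Bonnet, Grelier, and Miltzow [FSTTCS '20] leave open whether \textsc{Maximum Independent Set} is NP-hard when this number is at most~1.
That case has a $2^{\tilde O(n^{2/3})}$-time algorithm [Bonnet et al., SoCG '18], and every constant bound allows a quasipolynomial-time approximation scheme [Dvo\v{r}\'ak and Pek\'arek, JGT '23].

We give an exact algorithm running in time $n^{O(k\log^6 n)}$ on graphs with $\iocp(G)\le k$.
Hence the problem is not NP-hard for any fixed~$k$, unless all of NP can be solved in quasipolynomial time.
The algorithm remains quasipolynomial with polynomially bounded vertex weights.
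We also show that some bound on the weights is needed: with weights written in binary, the problem is NP-hard on graphs with $\iocp(G)\le 2$.
So the polynomial-time algorithm for graphs with few vertex-disjoint odd cycles [Fiorini et al., JACM '25], which handles arbitrary weights, has no induced counterpart unless P$=$NP.
\end{abstract}

\section{Introduction}\label{sec:intro}

In \textsc{Maximum Weight Independent Set} (\MWIS), we are given a graph with positive integer weights on its vertices, and we seek a heaviest set of pairwise non-adjacent vertices.
The case of unit weights is \textsc{Maximum Independent Set} (\MIS).
Both problems are NP-hard~\cite{GJ79}, and both reduce to a flow computation on bipartite graphs.
Their difficulty is therefore caused by odd cycles, and one may ask how many odd cycles an efficient algorithm can cope with.

One way of counting is the \emph{odd cycle packing number} $\ocp(G)$, the maximum number of vertex-disjoint odd cycles.
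For this parameter the answer is known.
\MWIS{} is polynomial-time solvable when $\ocp(G)\le 1$, by the work of Artmann, Weismantel, and Zenklusen on bimodular integer programs~\cite{AWZ17}.
Fiorini, Joret, Weltge, and Yuditsky~\cite{FJWY25} extended this to every constant bound.

A bound on $\ocp$ excludes even large cliques, so dense graphs call for the induced version.
Two cycles are \emph{independent} if they share no vertex and no edge joins them.
The \emph{induced odd cycle packing number} $\iocp(G)$ is the maximum number of pairwise independent odd cycles in~$G$.
This parameter comes from geometry: complements of disk graphs and of three-dimensional unit ball graphs satisfy $\iocp\le 1$~\cite{BGKRS18,Bonamy21}.
Bonnet, Giannopoulos, Kim, Rz\k{a}\.zewski, and Sikora~\cite{BGKRS18} obtained a $2^{\tilde O(n^{2/3})}$-time algorithm and a quasipolynomial-time approximation scheme (QPTAS) for \MIS{} when $\iocp(G)\le 1$.
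Dvo\v{r}\'ak and Pek\'arek~\cite{DP23} gave a QPTAS for every constant bound.
They also gave a randomized efficient approximation scheme when the optimum is linear in~$n$, improving on Bonamy et al.~\cite{Bonamy21}.

The exact complexity has remained unknown.
The next question is raised for $k=1$ by Bonnet, Grelier, and Miltzow~\cite{BGM20}, and Shi~\cite{Shi26} has recently listed the complexity of that case as open.

\begin{question}\label{q:hard}
Is there an integer $k$ such that \MIS{} is NP-hard on graphs with $\iocp(G)\le k$?
\end{question}

In the opposite direction, one could hope that the theorem of Fiorini et al.\ carries over.

\begin{question}\label{q:poly}
Is \MWIS{} polynomial-time solvable on graphs with $\iocp(G)\le k$, for every fixed~$k$?
\end{question}

More is known if independent cycles of both parities are excluded.
Bonamy et al.~\cite{Bonamy23} solve \MIS{} in quasipolynomial time on graphs with a bounded number of independent cycles.
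Bonnet, Duron, Geniet, Thomass\'e, and Wesolek~\cite{BDGTW23} extend this to graphs with no $tC_3\uplus C_4$ induced minor.
Chudnovsky, Reinald, and Thomass\'e~\cite{CRT26} extend it to graphs with few independent minor models of a fixed planar graph.
These algorithms branch until the instance is sparse or chordal, and then rely on a tree-decomposition.
That route is closed for $\iocp$, since all bipartite graphs have $\iocp=0$.
Table~\ref{tbl:summary} sums up the situation for odd cycles.

\begin{table}[ht]
\centering
\begin{tabular}{lccc}
\toprule
 & \MIS, previously & \MIS, now & \MWIS, binary weights\\
\midrule
$\ocp\le k$ & P~\cite{FJWY25} & P & P~\cite{FJWY25}\\
$\iocp\le 1$ & $2^{\tilde O(n^{2/3})}$~\cite{BGKRS18} & \fbox{$n^{O(\log^6 n)}$} & NP-hardness open\\
$\iocp\le k$, $k\ge2$ & QPTAS~\cite{DP23} & \fbox{$n^{O(k\log^6 n)}$} & \fbox{NP-hard}\\
\bottomrule
\end{tabular}
\caption{Independent sets in graphs with few odd cycles. The boxed entries are proved here.}
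\label{tbl:summary}
\end{table}

\medskip
\noindent\textbf{Our results.}
We answer both questions in the negative, under standard complexity assumptions.
The first result shows that a positive answer to Question~\ref{q:hard} would put NP in quasipolynomial time.

\begin{theorem}\label{thm:algo}
Given an integer $k\ge1$ and an $n$-vertex graph $G$ with $\iocp(G)\le k$ and weights in $\{1,\dots,W\}$, \MWIS{} can be solved deterministically in time $n^{O(k\log^3 n\,\log^3(nW))}$.
In particular, \MIS{} can be solved in time $n^{O(k\log^6 n)}$.
\end{theorem}

The running time is still quasipolynomial when $k$ is polylogarithmic.
As every graph has $\iocp(G)\le n/3$, the factor $k$ cannot be replaced by $k^{1-c}$ with $c>0$, unless the Exponential-Time Hypothesis fails~\cite{IPZ01}.
The case $k=1$ includes \textsc{Maximum Clique} on disk graphs and unit ball graphs, with no representation required.
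For arbitrary weights, we can round down to multiples of $\varepsilon/n$ times the largest weight and delete the vertices of weight zero.
This gives a $(1-\varepsilon)$-approximation in time $n^{O(k\log^3 n\,\log^3(n/\varepsilon))}$.

Our starting point is the branching rule with which Bonnet et al.~\cite[Section~4]{BDGTW23} eliminate short holes.
In their class, the closed neighborhood of a short hole meets every induced copy of~$tC_3$.
So the neighborhood of one of its vertices meets a constant fraction of the copies, and selecting that vertex makes their number drop geometrically.
Related rules appear in~\cite{GL20,PPR21,Bonamy23}.
In our class too, a typical odd cycle touches many others.
But all odd cycles may be long, so that no single vertex is worth branching on, and there may be exponentially many of them.

We therefore apply the rule to different objects.
We maintain a fractional matching, and our measure is the distance between the optimum and a bound given by that matching.
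The copies of $tC_3$ are replaced by a fractional packing of odd closed walks, each made of few alternating walks.
The vertex to branch on is replaced by an \emph{interval} of an alternating walk.
If the optimum contains an interval whose neighborhood meets much of the packing, we guess that interval, among polynomially many.
Otherwise, we can point to vertices on these walks that are mostly outside the optimum.
In both cases we modify the matching so that it exposes the vertices just found, and the measure drops.

The second case makes errors, which an exact algorithm must remove.
The key observation is that an error on an alternating walk requires a matching edge of that walk to be disjoint from the optimum.
Hence the new errors are only a small fraction of the old ones.
After polylogarithmically many branchings the total error is halved, and once it is small enough a 2-SAT instance finishes the job.

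\medskip
Our second result settles Question~\ref{q:poly}.
It also shows that the dependence on $W$ in Theorem~\ref{thm:algo} cannot be removed, unless NP is in quasipolynomial time.

\begin{theorem}\label{thm:hard}
\MWIS{} with weights written in binary is NP-hard on graphs with $\iocp(G)\le 2$.
\end{theorem}

We reduce from \MIS{} in general graphs.
Each Boolean choice is kept consistent by a wire, and every odd cycle has to use one of the wires.
To make the odd cycles touch, each wire passes through the gadgets of all the earlier choices, with one route for each of their two values.
The earlier choice then blocks one route and leaves the other intact.
Geometrically decreasing weights ensure that no choice can gain by unblocking both.

\medskip
Section~\ref{sec:prelim} fixes the notation and proves two auxiliary lemmas.
Theorem~\ref{thm:algo} is proved in Section~\ref{sec:algo}, and Theorem~\ref{thm:hard} in Section~\ref{sec:hard}.

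\section{Preliminaries}\label{sec:prelim}

We write $[i]$ for $\{1,\dots,i\}$.
For a function $f$ and a subset $T$ of its domain, $f(T):=\sum_{x\in T}f(x)$.
Inequalities between functions are pointwise, and $\one_x$ is the indicator function of~$\{x\}$.
In a graph $G=(V,E)$, the set $N(S)$ consists of all vertices with a neighbor in~$S$; it may intersect~$S$.
Two vertex sets \emph{touch} if they intersect or are joined by an edge.
Thus cycles are independent exactly when their vertex sets do not touch.

\paragraph{Fractional matchings.}
Let $w$ be the weight function on~$V$.
For $\Delta\colon E\to\Q$, put $d_\Delta(v):=\sum_{e\ni v}\Delta(e)$.
A \emph{fractional matching} is a function $M\colon E\to\Q_{\ge0}$ with $d_M\le w$.
Its \emph{exposure} is $p_M:=w-d_M$, and $M$ is \emph{perfect} if $p_M=0$.
For an independent set $X$, let $\miss_M(X)$ be the sum of $M(e)$ over the edges $e$ disjoint from~$X$.
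Every other edge has exactly one endpoint in $X$, so
\begin{equation}\label{eq:identity}
w(X)=M(E)-\miss_M(X)+p_M(X).
\end{equation}

We use the following theorem of Nemhauser and Trotter~\cite{NT75}.
One can compute in polynomial time disjoint sets $U,V'\subseteq V$ with two properties.
First, adding $U$ to any maximum weight independent set of $G[V']$ gives one of~$G$.
Second, the constant vector $\frac12$ maximizes $\sum_{v\in V'} w(v)x_v$ subject to $0\le x\le1$ and $x_u+x_v\le1$ for all edges $uv$ of $G[V']$.
By complementary slackness, $G[V']$ then has a perfect fractional matching.

In such a graph, any prescribed part of the exposure can be covered cheaply.

\begin{lemma}\label{lem:augment}
Suppose that $G$ has a perfect fractional matching.
Given a fractional matching $M$ and a function $r$ with $0\le r\le p_M$, one can compute in polynomial time a fractional matching $M'$ with $p_{M'}\le p_M-r$ and $M'(E)\le M(E)+r(V)$.
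\end{lemma}
\begin{proof}
The requirements form a linear program, so it suffices to show that $M'$ exists.
Let $M^*$ be perfect and let $D:=M^*-M$, so that $d_D=p_M$.
We define a flow on the nodes $v^+,v^-$, for $v\in V$.
If $D(uv)>0$, send $D(uv)$ units along each of the arcs $u^+\to v^-$ and $v^+\to u^-$.
If $D(uv)<0$, send $-D(uv)$ units along each of $v^-\to u^+$ and $u^-\to v^+$.
The net outflow of $v^+$ and the net inflow of $v^-$ both equal $p_M(v)$.

Decompose this flow into cycles and source-to-sink paths.
Discard the cycles, and scale each path from $u^+$ to $v^-$ by $\max\{r(u)/p_M(u),\,r(v)/p_M(v)\}\le1$.
The resulting flow $f$ has value at most $2r(V)$.
In $f$, the net outflow of $v^+$ and the net inflow of $v^-$ lie between $r(v)$ and $p_M(v)$.

Obtain $M'(e)$ by moving $M(e)$ towards $M^*(e)$ by the average of $f$ on the two arcs of~$e$.
Then $M'(e)$ lies between $M(e)$ and $M^*(e)$, so it is non-negative.
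Moreover, $d_{M'}(v)-d_M(v)$ is the average of the net outflow of $v^+$ and the net inflow of~$v^-$.
This gives $0\le p_{M'}\le p_M-r$.
Summing over $v$ shows that $2(M'(E)-M(E))$ is the value of~$f$.
\end{proof}

\paragraph{Conflicts in 2-CNF formulas.}
We consider 2-CNF formulas in which every clause has two distinct variables.
A clause is either \emph{hard}, or \emph{soft} with a positive rational \emph{capacity}.
The \emph{implication digraph} has the literals as nodes, and a clause $a\vee b$ gives the arcs $\bar a\to b$ and $\bar b\to a$.
A \emph{conflict} is a closed walk formed by a path from some variable $x$ to $\bar x$ and a path from $\bar x$ to~$x$.
A formula is satisfiable if and only if it has no conflict, and a satisfying assignment can then be found in linear time~\cite{APT79}.

A \emph{packing} assigns weights $\nu_C\ge0$ to the conflicts so that every soft clause is used at most up to its capacity.
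Here $C$ uses $\nu_C$ each time it traverses one of the two arcs of the clause.
The \emph{value} of the packing is $\sum_C\nu_C$.

The next lemma is a flow-cut theorem of the kind proved by Klein, Plotkin, Rao, and Tardos~\cite{KPRT97}.
Its proof is the region-growing argument of Garg, Vazirani, and Yannakakis~\cite{GVY96}, and we include it only for completeness.

\begin{lemma}\label{lem:flowcut}
Let $F$ be such a formula with $s$ variables, whose hard clauses are jointly satisfiable.
Let $\tau$ be the least total capacity of the violated clauses, over the assignments that satisfy all hard clauses.
One can compute in polynomial time a packing of value at least $\tau/(12\ln(2s+1))$, supported on $s^{O(1)}$ conflicts.
\end{lemma}
\begin{proof}
A packing of maximum value $\nu$ is found by linear programming.
For each variable $x$, take a flow from $x$ to $\bar x$ and a flow from $\bar x$ to $x$ of equal value.
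Impose the capacities on the sum of all flows, and maximize the total value.
Then decompose the flows into paths and pair them up.
The program is bounded because every conflict uses a soft clause.
If $\nu=0$, there is no conflict and $\tau=0$, so assume $\nu>0$.

Write $c$ for the capacities.
By duality, the soft clauses $K$ can be given lengths $\lambda(K)\ge0$ with $\sum_K c(K)\lambda(K)=\nu$, so that every conflict has length at least~1.
Hard clauses have length~0, and arcs inherit the length and capacity of their clause.

We build an assignment in steps.
In each step we keep only the clauses whose two variables are unassigned, and measure distances in their implication digraph.
Take an unassigned variable $x$, and choose $a\in\{x,\bar x\}$ with $\dist(a,\bar a)\ge\frac12$.
For $y\ge0$, let $B_y$ be the set of literals at distance at most $y$ from~$a$.
If $y<\frac14$, then $B_y$ contains no pair $b,\bar b$, since $\dist(b,\bar a)=\dist(a,\bar b)$.
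No hard arc leaves~$B_y$.
Let $\cut(y)$ be the total capacity of the arcs leaving $B_y$, and put
\[
\vol(y):=\frac{\nu}{s}+\sum_{\substack{\text{soft arcs } e=(b,b')\\ b\in B_y}} c(e)\,\min\{\lambda(e),\,y-\dist(a,b)\}.
\]
This function is continuous and piecewise linear, and its right derivative is at least $\cut(y)$.
It takes values between $\nu/s$ and $(2s+1)\nu/s$.
Hence some $y\in[0,\frac14)$ satisfies $\cut(y)\le4\ln(2s+1)\vol(y)$, as otherwise $\vol(\frac14)>(2s+1)\vol(0)$.

Set all literals of $B_y$ to true.
Every kept clause with a newly assigned variable is now satisfied or has an arc leaving~$B_y$.
Each arc contributes to the volume of at most one step, and there are at most $s$ steps.
So the volumes sum to at most $3\nu$, and $\tau\le12\ln(2s+1)\,\nu$.
\end{proof}

\section{Quasipolynomial algorithm in graphs with $\iocp\le k$}\label{sec:algo}

Throughout this section, $G=(V,E)$ has $n\ge2$ vertices, weights $w\colon V\to[W]$, and $\iocp(G)\le k$, where $1\le k\le n$.
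We assume that $G$ has a perfect fractional matching.
We fix a maximum weight independent set $I$, which is used only in the analysis.
The algorithm is assumed to know the number $\alpha:=w(I)$.
Both assumptions are removed at the end of the section.
We set
\[
L:=\lceil12\ln(4n+1)\rceil,\qquad \Lambda:=\lceil\ln(2n^3W)\rceil,\qquad R:=kL^3\Lambda^2.
\]

Our goal is a fractional matching of total weight close to $\alpha$ that puts almost no exposure on~$I$.
To get there, we move the exposure around, and keep track of the part that has yet to be moved.
A \emph{state} is a pair $(M,r)$, where $M$ is a fractional matching and $0\le r\le p_M$.
We call $r$ the \emph{pending} exposure and $z:=p_M-r$ the \emph{settled} exposure.
Likewise $z'$, $z_0$, and so on, denote the settled exposures of states $(M',r')$, $(M_0,r_0)$, and so on.
The \emph{measure} of a state is
\[
\Phi(M,r):=M(E)+\tfrac12\,r(V)-\alpha.
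\]
Since $2M(E)+r(V)\le w(V)$, the measure is at most $nW/2$.

We describe a state by a 2-CNF formula, in the spirit of the known link between vertex covers, matchings, and 2-SAT~\cite{MRSSS11}.
The formula $F(M,r)$ has two \emph{copies} $x_v^1,x_v^2$ of a variable for each $v\in V$.
Its clauses are:
\begin{itemize}
\item the hard clause $\bar x_u^i\vee\bar x_v^i$, for each $uv\in E$ and $i\in[2]$;
\item the \emph{matching clause} $x_u^i\vee x_v^i$, of capacity $M(uv)$, for each $uv\in E$ and $i\in[2]$;
\item the \emph{link clause} $x_v^1\vee x_v^2$, of capacity $r(v)$, for each $v\in V$.
\end{itemize}
Clauses of capacity zero are omitted.

\begin{lemma}\label{lem:packing}
If $\Phi:=\Phi(M,r)$ is positive, one can compute in polynomial time a packing of $n^{O(1)}$ conflicts of $F(M,r)$ with value exactly $\Phi/L$.
\end{lemma}
\begin{proof}
An assignment satisfying the hard clauses is a pair of independent sets $X_1,X_2$.
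The clauses it violates have total capacity
\[
\tau=\miss_M(X_1)+\miss_M(X_2)+r(V\setminus(X_1\cup X_2)).
\]
By~\eqref{eq:identity} and $p_M\ge r$,
\[
2\alpha\ge w(X_1)+w(X_2)\ge 2M(E)+r(V)-\tau,
\]
that is, $\tau\ge2\Phi$.
Apply Lemma~\ref{lem:flowcut} with $s=2n$, and scale the packing down.
\end{proof}

Let $C$ be a conflict of $F(M,r)$.
We write $V(C)$ for the set of vertices of $G$ that have a literal on~$C$.
Let $\mu_C(e)$ count the traversals by $C$ of the two matching clauses of the edge $e$, and let $\rho_C(v)$ count those of the link clause of~$v$.
Every packing satisfies
\begin{equation}\label{eq:capacity}
\sum_C\nu_C\,\mu_C\le 2M\qquad\text{and}\qquad\sum_C\nu_C\,\rho_C\le r.
\end{equation}
A \emph{chain} of $C$ is a sequence $(a_0,\dots,a_q)$ of vertices of $V(C)$, together with a walk $a_0b_1a_1b_2\cdots b_qa_q$ in $G$, such that each edge $e$ occurs at most $\mu_C(e)$ times among $b_1a_1,\dots,b_qa_q$.
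Only the $a_i$ count as vertices of the chain.
The chain is \emph{rooted} if $\rho_C(a_0)\ge1$.

\begin{lemma}\label{lem:conflict}
Every conflict $C$ of $F(M,r)$ has the following properties, and the objects involved can be computed in polynomial time.
\begin{enumerate}
\item[(a)] The graph $G[V(C)]$ has no isolated vertex and contains an odd cycle.
\item[(b)] The set $V(C)$ is covered by at most $2\max\{1,\rho_C(V)\}$ chains, all rooted if $\rho_C(V)\ge1$.
\item[(c)] For each $a\in V(C)$ there are $\Delta_{C,a}\colon E\to\Q$ and $\sigma_{C,a}\colon V\to\{0,1\}$ with
\[
\Delta_{C,a}\ge-\mu_C,\qquad \sigma_{C,a}\le\rho_C,\qquad \sigma_{C,a}(V)\le1,\qquad d_{\Delta_{C,a}}=\sigma_{C,a}-\one_a.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Hard arcs go from positive to negative literals, and soft arcs from negative to positive ones.
So the two kinds alternate along~$C$.
Let $x$ be a variable such that $C$ visits both $x$ and~$\bar x$.

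(a) Every literal of $C$ is incident to a hard arc of $C$, so no vertex is isolated.
The part of $C$ from $x$ to $\bar x$ has an odd number of arcs.
An even number of them are link arcs, because this part ends in the copy where it starts.
The other arcs trace a closed walk of odd length in $G[V(C)]$.

(b) Remove all link arcs from $C$, or a single soft arc if there is no link arc.
Each piece stays in one copy, and reads
\[
x_{a_0}\to\bar x_{b_1}\to x_{a_1}\to\cdots\to\bar x_{b_q}\to x_{a_q}\to\bar x_{b_{q+1}}.
\]
Both $(a_0,\dots,a_q)$ and $(b_{q+1},\dots,b_1)$ are chains.
They are rooted if the removed arcs are link arcs.

(c) Suppose first that $\rho_C(V)\ge1$.
Then $a=a_i$ in some rooted chain, and we take
\[
\Delta_{C,a}:=\sum_{j=1}^{i}(\one_{a_{j-1}b_j}-\one_{b_ja_j})\qquad\text{and}\qquad\sigma_{C,a}:=\one_{a_0}.
\]

Suppose now that $\rho_C(V)=0$, so that $C$ stays in one copy.
Reversing $C$ and negating its literals gives a closed walk $\bar C$ that uses the same clauses and also visits~$x$.
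One of $C,\bar C$ visits $\bar x_a$, and the other visits~$x_a$.
Follow the former from $\bar x_a$ to $x$, and then the latter from $x$ to~$x_a$.
This walk uses each clause at most twice as often as $C$ does.
It traces a closed walk $e_1,\dots,e_{2q+1}$ from $a$ to $a$ in $G$, in which the edges of odd index come from matching clauses.
Take $\Delta_{C,a}:=\frac12\sum_j(-1)^j\one_{e_j}$ and $\sigma_{C,a}:=0$.
\end{proof}

Item~(c) lets us settle exposure on any vertex of a conflict.
Fix a packing, and choose amounts $\theta(C,a)\ge0$, for $a\in V(C)$, with $\sum_a\theta(C,a)\le\nu_C/2$ for every~$C$.
To \emph{push} these amounts is to pass to
\[
M':=M+\sum_{C,a}\theta(C,a)\,\Delta_{C,a},\qquad r':=r-\sum_{C,a}\theta(C,a)\,\sigma_{C,a}.
\]
By~\eqref{eq:capacity}, both $M'$ and $r'$ are non-negative.
Summing the last equation of~(c) over $V$ gives $2\Delta_{C,a}(E)=\sigma_{C,a}(V)-1\le0$.
It follows that $(M',r')$ is a state with $M'(E)\le M(E)$ and $r'\le r$, and that
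\begin{equation}\label{eq:push}
z'=z+\sum_{C,a}\theta(C,a)\,\one_a,\qquad \Phi(M',r')=\Phi(M,r)-\frac12\sum_{C,a}\theta(C,a).
\end{equation}

We come to the branching rule.
This is the only place where the bound on $\iocp(G)$ is used.

\begin{proposition}\label{prop:branch}
Let $0<\varepsilon\le1$, and let $(M,r)$ be a state of measure $\Phi>0$ with $r(V)\le18\Phi$.
One can compute in polynomial time one \emph{light child} and $n^{O(1)}$ \emph{heavy children}, each a state $(M',r')$ with $M'(E)\le M(E)$ and $r'\le r$, such that:
\begin{enumerate}
\item[(i)] the light child has measure at most $\bigl(1-\frac1{16L}\bigr)\Phi$, and each heavy child has measure at most $\bigl(1-\frac{\varepsilon}{2304kL^2}\bigr)\Phi$;
\item[(ii)] some heavy child has $z'(I)=z(I)$, or the light child has $z'(I)\le z(I)+\varepsilon\miss_M(I)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take the packing of value $\nu=\Phi/L$ from Lemma~\ref{lem:packing}, and consider only the conflicts in its support.
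For $S\subseteq V$, let $t(S)$ be the total weight of the conflicts $C$ such that $V(C)$ meets $N(S)$.
The function $t$ is monotone and subadditive.
Call a conflict $C$ \emph{good} if $t(V(C))\ge\nu/(2k)$ and $\rho_C(V)\le72L$.

\begin{claim}\label{cl:good}
The good conflicts have total weight at least $\nu/4$.
\end{claim}
\begin{claimproof}
Let $\mathcal B$ be the set of conflicts with $t(V(C))<\nu/(2k)$.
Choose a maximal family $C_1,\dots,C_j$ in $\mathcal B$ whose vertex sets pairwise do not touch.
By Lemma~\ref{lem:conflict}(a), we have $j\le k$.
For each $C\in\mathcal B$, the set $V(C)$ touches some $V(C_i)$.
It then meets $N(V(C_i))$, because $G[V(C_i)]$ has no isolated vertex.
So $\mathcal B$ has weight at most $\sum_i t(V(C_i))\le\nu/2$.

By~\eqref{eq:capacity}, $\sum_C\nu_C\,\rho_C(V)\le r(V)\le18L\nu$.
So the conflicts with $\rho_C(V)>72L$ have weight at most~$\nu/4$.
\end{claimproof}

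Set $h:=\nu/(576kL)$.
The vertex set of a good conflict $C$ is covered by at most $144L$ chains.
By subadditivity, one of them has a vertex set with $t$-value at least~$2h$.
Fix such a chain $Q_C=(a_0,\dots,a_q)$.
An \emph{interval} of $Q_C$ is a set of the form $\{a_i,a_{i+1},\dots,a_j\}$.

\smallskip
\emph{Heavy children.}
We create one child for each good $C$ and each interval $S$ of $Q_C$ with $t(S)\ge\varepsilon h$.
For every conflict $C'$ such that $V(C')$ meets $N(S)$, pick one vertex $a\in V(C')\cap N(S)$ and set $\theta(C',a):=\nu_{C'}/2$.
Push these amounts.
By~\eqref{eq:push}, the measure drops by $t(S)/4\ge\varepsilon\Phi/(2304kL^2)$.
If $S\subseteq I$, then $N(S)$ is disjoint from $I$, and so $z'(I)=z(I)$.

\smallskip
\emph{The light child.}
For a good $C$ with $Q_C=(a_0,\dots,a_q)$, put $T_{-1}:=0$ and $T_i:=t(\{a_0,\dots,a_i\})$, and define
\[
\pi_{C,i}:=\frac{\min\{T_i,h\}-\min\{T_{i-1},h\}}{h}\qquad(0\le i\le q).
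\]
These numbers are non-negative, and they sum to~1 since $T_q\ge2h$.
Set $\theta(C,a):=\frac{\nu_C}2\sum_{i:\,a_i=a}\pi_{C,i}$ for all good $C$, and push these amounts.
By~\eqref{eq:push} and Claim~\ref{cl:good}, the measure drops by at least $\nu/16=\Phi/(16L)$.
This proves~(i).

\smallskip
For~(ii), we may assume that $t(S)<\varepsilon h$ for every interval $S\subseteq I$ of every~$Q_C$.
Otherwise the corresponding heavy child has $z'(I)=z(I)$.

\begin{claim}\label{cl:error}
Every good conflict $C$ satisfies $\sum_{i:\,a_i\in I}\pi_{C,i}\le\varepsilon\sum_{e:\,e\cap I=\emptyset}\mu_C(e)$.
\end{claim}
\begin{claimproof}
Let $i,i+1,\dots,j$ be a maximal run of indices whose vertices lie in $I$, and let $S:=\{a_i,\dots,a_j\}$.
By subadditivity, $T_j-T_{i-1}\le t(S)<\varepsilon h$.
So the run contributes less than $\varepsilon$ to the left-hand side.

If $j=q$, then $T_{i-1}>2h-\varepsilon h\ge h$, and the run contributes nothing.
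If $j<q$, then $a_{j+1}\notin I$ by maximality, and $b_{j+1}\notin I$ because it is adjacent to~$a_j$.
Thus the edge $b_{j+1}a_{j+1}$ is disjoint from~$I$.
By the definition of a chain, this happens for at most $\sum_{e:\,e\cap I=\emptyset}\mu_C(e)$ indices~$j$.
\end{claimproof}

By~\eqref{eq:push}, Claim~\ref{cl:error}, and~\eqref{eq:capacity}, the light child satisfies
\[
z'(I)-z(I)\le\varepsilon\sum_{e:\,e\cap I=\emptyset}\ \sum_C\frac{\nu_C}2\,\mu_C(e)\le\varepsilon\miss_M(I).\qedhere
\]
\end{proof}

The error in~(ii) is proportional to $\miss_M(I)$, however large the measure is.
This allows us to apply the rule exhaustively.

\begin{lemma}\label{lem:iterate}
Given $\delta>1/n^2$ and a state $(M_0,r_0)$, one can compute a list of $n^{O(R)}$ states with the following property.
If $M_0(E)\le\alpha+4\delta$ and $p_{M_0}(I)\le\delta$, then the list contains a state $(M,r)$ with
\[
\Phi(M,r)\le\delta/4,\qquad M(E)\le M_0(E),\qquad r\le r_0,\qquad z(I)\le z_0(I)+\delta/4.
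\]
The computation is a branching of depth $O(R)$, with polynomial time per node.
\end{lemma}
\begin{proof}
Set $\varepsilon:=1/(384L\Lambda)$, and grow a tree from $(M_0,r_0)$.
A state $(M,r)$ of measure $\Phi\le\delta/4$ is added to the list.
Any other state is discarded if $r(V)>18\Phi$, and otherwise receives the children given by Proposition~\ref{prop:branch}.

The measure starts at most at $nW/2$, and $e^{-\Lambda}nW/2\le1/(4n^2)<\delta/4$.
By~(i), every branch has at most $16L\Lambda$ light steps and at most $2304kL^2\Lambda/\varepsilon=O(R)$ heavy steps.
This bounds the size of the tree.

Assume now that $M_0(E)\le\alpha+4\delta$ and $p_{M_0}(I)\le\delta$.
We descend from the root, always moving to a child provided by~(ii).
We show by induction that, after $j$ light steps, the current state $(M,r)$ has $z(I)\le z_0(I)+6j\varepsilon\delta$.
As $j\le16L\Lambda$, this bound is at most $z_0(I)+\delta/4$.
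Together with $r\le r_0$, it gives $p_M(I)\le2\delta$.
Applying~\eqref{eq:identity} to $I$, we obtain
\[
\miss_M(I)=M(E)-\alpha+p_M(I)\le6\delta\qquad\text{and}\qquad\alpha-M(E)\le p_M(I)\le2\delta.
\]
By the first inequality, the next step preserves the induction hypothesis.
By the second, whenever $\Phi>\delta/4$,
\[
r(V)=2\Phi+2(\alpha-M(E))\le2\Phi+4\delta<18\Phi.
\]
So the current state is never discarded, and the descent ends at a listed state as required.
\end{proof}

Call a fractional matching $M$ a \emph{$\delta$-guide} if $M(E)\le\alpha+\delta$ and $p_M(I)\le\delta$.
Two applications of Lemma~\ref{lem:iterate} halve~$\delta$.
The first moves the exposure away from $I$, and the second lowers the weight of the matching.

\begin{lemma}\label{lem:halve}
Given $\delta>1/n^2$ and a fractional matching $M$, a branching of depth $O(R)$, with polynomial time per node, computes a list of $n^{O(R)}$ fractional matchings.
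If $M$ is a $\delta$-guide, the list contains a $\delta/2$-guide.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:iterate} to the state $(M,p_M)$, whose settled exposure is zero.
For each listed state $(M_1,r_1)$, apply Lemma~\ref{lem:augment} to $M_1$ and $r_1$, and call the result~$M_2$.
Then apply Lemma~\ref{lem:iterate} to $(M_2,0)$, and output the matchings of all the listed states.

Suppose that $M$ is a $\delta$-guide.
The first list contains a state $(M_1,r_1)$ of measure at most $\delta/4$ with $M_1(E)\le\alpha+\delta$, $r_1(I)\le\delta$, and $z_1(I)\le\delta/4$.
By~\eqref{eq:identity}, $\alpha-M_1(E)\le p_{M_1}(I)\le5\delta/4$.
Hence
\[
r_1(V)=2\Phi(M_1,r_1)+2(\alpha-M_1(E))\le3\delta.
\]
It follows that $M_2(E)\le\alpha+4\delta$ and $p_{M_2}(I)\le z_1(I)\le\delta/4$.
So the second list contains a state $(M_3,0)$ with $M_3(E)-\alpha\le\delta/4$ and $p_{M_3}(I)\le p_{M_2}(I)+\delta/4\le\delta/2$.
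\end{proof}

It remains to iterate Lemma~\ref{lem:halve} and to read off a solution.

\begin{restateA}
Given an integer $k\ge1$ and an $n$-vertex graph $G$ with $\iocp(G)\le k$ and weights in $[W]$, \MWIS{} can be solved deterministically in time $n^{O(k\log^3 n\,\log^3(nW))}$.
\end{restateA}
\begin{proof}
Passing to an induced subgraph does not increase $\iocp$.
So by the theorem of Nemhauser and Trotter, we may assume that $G$ has a perfect fractional matching, which we compute.
We may also assume that $n\ge2$ and $k\le n$.
Suppose for now that $\alpha$ is known.

The perfect fractional matching is a $\delta$-guide for $\delta=nW$.
While $\delta>1/n^2$, apply Lemma~\ref{lem:halve} to every matching of the current list, and halve~$\delta$.
After $O(\Lambda)$ rounds we have $\delta\le1/n^2$, and a list of $n^{O(R\Lambda)}$ matchings that contains a $\delta$-guide.

For each $M$ in this list, we look for an independent set $X$ that meets every edge $e$ with $M(e)>2\delta$.
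This is an instance of 2-SAT.
Let $M$ be a $\delta$-guide.
By~\eqref{eq:identity}, $\miss_M(I)\le2\delta$, so $I$ is a solution of that instance.
Also by~\eqref{eq:identity}, $M(E)\ge\alpha-\delta$, and every solution $X$ satisfies
\[
w(X)\ge M(E)-2\delta|E|\ge\alpha-\delta(2|E|+1)>\alpha-1.
\]
As the weights are integers, $X$ is optimal.

Since $\alpha$ is not known, we run this procedure for each candidate value in $[nW]$, and return the heaviest independent set found.
With a wrong value, the packing computed for Lemma~\ref{lem:packing} may have value less than $\Phi/L$, in which case we abandon the branch.
The bounds on the depth and on the number of children do not otherwise depend on the value being right.

Finally we bound the size of the numbers.
Each step solves a linear program with $n^{O(1)}$ variables and constraints, whose matrix has entries in $\{0,\pm1\}$, and decomposes flows into paths.
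It then evaluates $n^{O(1)}$ expressions, each a constant-depth combination of sums, minima, products, and quotients.
So one step multiplies the encoding length of the data by at most $n^{O(1)}$; see~\cite{Schrijver86}.
A branch has $O(R\Lambda)$ steps, so all encoding lengths stay within $n^{O(R\Lambda)}$.
The total time is $n^{O(R\Lambda)}$, and $R\Lambda=O(k\log^3 n\,\log^3(nW))$.
\end{proof}

\section{NP-hardness with large weights in graphs with $\iocp\le 2$}\label{sec:hard}

Let $H$ be a graph with vertex set $[m]$.
We build a weighted graph $G$ with vertices
\[
a^s_{\ell,j}\ \text{ and }\ b^s_{\ell,j},\qquad\text{for }1\le j\le\ell\le m\text{ and }s\in\{0,1\}.
\]
We call $\ell$ the \emph{level} of such a vertex, $j$ its \emph{section}, and $s$ its \emph{label}.
The four vertices with $j=\ell$ are the \emph{terminals} of level~$\ell$.
Put $A_j^s:=\{a^s_{\ell,j}:\ell\ge j\}$ and $B_j^s:=\{b^s_{\ell,j}:\ell\ge j\}$.
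The edge set is the union of the following three sets.
\begin{itemize}
\item \emph{Section edges.} For all $j$ and $s$, join every vertex of $A_j^s$ to every vertex of $B_j^{1-s}$.
\item \emph{Wire edges.} For each $\ell$, add all edges between consecutive sets in the sequence
\[
\{a^1_{\ell,\ell}\},\ \{a^0_{\ell,1},a^1_{\ell,1}\},\ \{b^0_{\ell,1},b^1_{\ell,1}\},\ \dots,\ \{a^0_{\ell,\ell-1},a^1_{\ell,\ell-1}\},\ \{b^0_{\ell,\ell-1},b^1_{\ell,\ell-1}\},\ \{a^0_{\ell,\ell}\}.
\]
For $\ell=1$ the sequence consists of the two singletons only.
The edges between its first two sets are the \emph{twist edges} of level~$\ell$.
\item \emph{Test edges.} For each $ij\in E(H)$ with $i<j$, join $a^1_{i,i}$ to $b^1_{j,j}$.
\end{itemize}
Every edge that is not a twist edge joins an $a$-vertex to a $b$-vertex.

\begin{lemma}\label{lem:iocp}
The graph $G$ satisfies $\iocp(G)\le2$.
\end{lemma}
\begin{proof}
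Say that a cycle
\begin{itemize}
\item \emph{crosses} section $j$ if it meets both $A_j^s$ and $B_j^s$, for some $s$;
\item \emph{turns} at section $j$ if it meets both $A_j^s$ and $B_j^{1-s}$, for some $s$;
\item \emph{closes} at section $j$ if it contains both $a^0_{j,j}$ and $a^1_{j,j}$.
\end{itemize}

\begin{claim}\label{cl:follow}
For every odd cycle $C$ there is an index $j(C)$ such that $C$ turns or closes at section $j(C)$, and crosses every section $i<j(C)$.
\end{claim}
\begin{claimproof}
Being odd, $C$ contains a twist edge, say of level~$\ell$.
Traverse $C$ from $a^1_{\ell,\ell}$, starting with that edge.
Consider the longest initial segment of this traversal that is a prefix of a sequence of the form
\[
a^1_{\ell,\ell},\ a^{s_1}_{\ell,1},\ b^{s_1}_{\ell,1},\ \dots,\ a^{s_{\ell-1}}_{\ell,\ell-1},\ b^{s_{\ell-1}}_{\ell,\ell-1},\ a^0_{\ell,\ell}.
\]
It has at least two vertices.
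If it is the whole sequence, take $j(C):=\ell$.

Otherwise its last vertex $y$ lies in a section $j<\ell$, and $C$ crosses all earlier sections.
The next vertex $y'$ on $C$ is not the predecessor of $y$, and does not extend the segment.
As $y$ is not a terminal, only two cases remain.
If $yy'$ is a section edge, then $C$ turns at section~$j$.
If not, then $j\ge2$, $y=a^{s_j}_{\ell,j}$, and $y'=b^{1-s_{j-1}}_{\ell,j-1}$.
Then $C$ turns at section $j-1$, since it also contains $a^{s_{j-1}}_{\ell,j-1}$.
\end{claimproof}

Suppose that $C_1,C_2,C_3$ are pairwise independent odd cycles, and let $j:=\min_i j(C_i)$.
Each of the three crosses, turns, or closes at section $j$, and at least one turns or closes there.
For $s\in\{0,1\}$, let $K^s$ be the complete bipartite graph with sides $A_j^s$ and $B_j^{1-s}$.
A cycle that crosses or closes at section $j$ meets both $K^0$ and~$K^1$.
A cycle that turns there meets both sides of some $K^s$, and so touches every cycle that meets this~$K^s$.

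Assume that one of the three cycles meets both sides of~$K^s$.
The other two then avoid $K^s$, so they neither cross nor close.
Hence both meet the two sides of $K^{1-s}$, and they touch each other, a contradiction.

So no cycle turns at section $j$, and one of them, say $C_1$, closes there.
If $C_2$ closes too, it shares vertices with~$C_1$.
If $C_2$ crosses, it contains a vertex of some $B_j^s$, which is adjacent to $a^{1-s}_{j,j}\in V(C_1)$.
Both cases are contradictions.
\end{proof}

We now define the weights.
Let $\omega_\ell:=(10m)^{m+1-\ell}$.
The terminals $b^0_{\ell,\ell}$ and $b^1_{\ell,\ell}$ have \emph{base weight} $\omega_\ell$, and all other vertices of level $\ell$ have base weight $2\omega_\ell$.
The weight $w$ of a vertex is its base weight, plus a \emph{bonus} of~1 for the vertices $a^1_{\ell,\ell}$.
Set $T:=\sum_{\ell=1}^m(2\ell+1)\omega_\ell$.

\begin{lemma}\label{lem:value}
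The maximum weight of an independent set of $G$ is $T+\alpha(H)$, where $\alpha(H)$ is the independence number of~$H$.
\end{lemma}
\begin{proof}
Let $S$ be an independent set of $H$.
Put $s_\ell:=1$ if $\ell\in S$, and $s_\ell:=0$ otherwise.
At level $\ell$, select the terminals $a^{s_\ell}_{\ell,\ell}$ and $b^{s_\ell}_{\ell,\ell}$.
Also select $b^{s_j}_{\ell,j}$ for all $j<\ell$ if $s_\ell=1$, and $a^{s_j}_{\ell,j}$ for all $j<\ell$ if $s_\ell=0$.
All selected vertices of section $j$ have label $s_j$, so they span no section edge.
They span no wire edge, since each wire is met only in every other set of its sequence.
They span no test edge, since $S$ is independent.
Their weight is $T+|S|$.

Conversely, let $X$ be an independent set of $G$ with $w(X)\ge T$.
We prove by induction on $\ell$ that $X$ has base weight exactly $(2\ell+1)\omega_\ell$ at level $\ell$, and that its terminals at that level are $a^{s_\ell}_{\ell,\ell}$ and $b^{s_\ell}_{\ell,\ell}$ for some label~$s_\ell$.

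Assume this for all $j<\ell$.
Because of the section edges, $X$ has no vertex of label $1-s_j$ in section~$j$.
So the vertices of $X$ at level $\ell$ lie on the path
\[
b^0_{\ell,\ell},\ a^1_{\ell,\ell},\ a^{s_1}_{\ell,1},\ b^{s_1}_{\ell,1},\ \dots,\ a^{s_{\ell-1}}_{\ell,\ell-1},\ b^{s_{\ell-1}}_{\ell,\ell-1},\ a^0_{\ell,\ell},\ b^1_{\ell,\ell}.
\]
Its two ends have base weight $\omega_\ell$, and its $2\ell$ inner vertices have base weight $2\omega_\ell$.
The set $X$ contains at most $\ell$ inner vertices.

Suppose that $X$ contains fewer than $\ell$ inner vertices, or no end.
Its base weight at level $\ell$ is then at most $2\ell\omega_\ell$.
A later level $j$ has total base weight at most $8m\omega_j$, and the bonuses sum to~$m$.
Therefore
\[
w(X)\le T-\omega_\ell+\sum_{j>\ell}8m\omega_j+m\le T-\omega_\ell+\tfrac89\omega_\ell+\tfrac1{10}\omega_\ell<T,
\]
a contradiction.

So $X$ contains $\ell$ inner vertices and some end $b^s_{\ell,\ell}$.
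Any $\ell$ pairwise non-adjacent inner vertices include $a^0_{\ell,\ell}$ or $a^1_{\ell,\ell}$.
As $b^s_{\ell,\ell}$ excludes $a^{1-s}_{\ell,\ell}$, the set $X$ contains $a^s_{\ell,\ell}$, which in turn excludes $b^{1-s}_{\ell,\ell}$.
This completes the induction, with $s_\ell:=s$.

By the test edges, $S:=\{\ell:s_\ell=1\}$ is independent in $H$, and $w(X)=T+|S|$.
\end{proof}

\begin{restateB}
\MWIS{} with weights written in binary is NP-hard on graphs with $\iocp(G)\le 2$.
\end{restateB}
\begin{proof}
The graph $G$ has $2m(m+1)$ vertices and weights of $O(m\log m)$ bits, and it is built from $H$ in polynomial time.
By Lemmas~\ref{lem:iocp} and~\ref{lem:value}, this is a reduction from \MIS{} in general graphs.
\end{proof}

\section{Conclusion}

For every fixed $k\ge2$, \MWIS{} is NP-hard on graphs with $\iocp(G)\le k$, yet it is not strongly NP-hard unless NP is in quasipolynomial time.
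Two questions are left open by our proofs.

The first is whether \MIS{} is solvable in polynomial time for every fixed~$k$.
We have not tried to optimize the exponent in Theorem~\ref{thm:algo}, but the method makes a guess at each of logarithmically many scales, so a constant exponent will need a further idea.

The second concerns arbitrary weights when $\iocp(G)\le1$.
The bound~2 in Lemma~\ref{lem:iocp} comes from the two complete bipartite graphs in each section, which two cycles can use without touching.
We do not know whether a reduction can avoid this, or whether \MWIS{} has a quasipolynomial-time algorithm in that class regardless of the weights.

\begin{thebibliography}{99}

\bibitem{AWZ17}
S.~Artmann, R.~Weismantel, and R.~Zenklusen.
A strongly polynomial algorithm for bimodular integer linear programming.
In \emph{STOC}, 2017.

\bibitem{APT79}
B.~Aspvall, M.~F. Plass, and R.~E. Tarjan.
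A linear-time algorithm for testing the truth of certain quantified Boolean formulas.
\emph{Inf. Process. Lett.}, 8(3):121--123, 1979.

\bibitem{Bonamy21}
M.~Bonamy, \'E.~Bonnet, N.~Bousquet, P.~Charbit, P.~Giannopoulos, E.~J. Kim, P.~Rz\k{a}\.zewski, F.~Sikora, and S.~Thomass\'e.
EPTAS and subexponential algorithm for maximum clique on disk and unit ball graphs.
\emph{J. ACM}, 68(2), 2021. arXiv:2110.15419.

\bibitem{Bonamy23}
M.~Bonamy, \'E.~Bonnet, H.~D\'epr\'es, L.~Esperet, C.~Geniet, C.~Hilaire, S.~Thomass\'e, and A.~Wesolek.
Sparse graphs with bounded induced cycle packing number have logarithmic treewidth.
In \emph{SODA}, 2023.

\bibitem{BDGTW23}
\'E.~Bonnet, J.~Duron, C.~Geniet, S.~Thomass\'e, and A.~Wesolek.
Maximum Independent Set when excluding an induced minor: $K_1+tK_2$ and $tC_3\uplus C_4$.
In \emph{ESA}, 2023.

\bibitem{BGKRS18}
\'E.~Bonnet, P.~Giannopoulos, E.~J. Kim, P.~Rz\k{a}\.zewski, and F.~Sikora.
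QPTAS and subexponential algorithm for maximum clique on disk graphs.
In \emph{SoCG}, 2018. arXiv:1712.05010.

\bibitem{BGM20}
\'E.~Bonnet, N.~Grelier, and T.~Miltzow.
Maximum clique in disk-like intersection graphs.
In \emph{FSTTCS}, 2020. arXiv:2003.02583.

\bibitem{CRT26}
M.~Chudnovsky, A.~Reinald, and S.~Thomass\'e.
Forbidding anticomplete planar minors: induced Erd\H{o}s--P\'osa property and Maximum Independent Set in QP.
arXiv:2607.09646, 2026.

\bibitem{DP23}
Z.~Dvo\v{r}\'ak and J.~Pek\'arek.
Induced odd cycle packing number, independent sets, and chromatic number.
\emph{J. Graph Theory}, 2023. arXiv:2001.02411.

\bibitem{FJWY25}
S.~Fiorini, G.~Joret, S.~Weltge, and Y.~Yuditsky.
Integer programs with bounded subdeterminants and two nonzeros per row.
\emph{J. ACM}, 2025.

\bibitem{GJ79}
M.~R. Garey and D.~S. Johnson.
\emph{Computers and Intractability: A Guide to the Theory of NP-Completeness}.
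Freeman, 1979.

\bibitem{GVY96}
N.~Garg, V.~V. Vazirani, and M.~Yannakakis.
Approximate max-flow min-(multi)cut theorems and their applications.
\emph{SIAM J. Comput.}, 25(2):235--251, 1996.

\bibitem{GL20}
P.~Gartland and D.~L. Lokshtanov.
Independent set on $P_k$-free graphs in quasi-polynomial time.
In \emph{FOCS}, 2020.

\bibitem{IPZ01}
R.~Impagliazzo, R.~Paturi, and F.~Zane.
Which problems have strongly exponential complexity?
\emph{J. Comput. Syst. Sci.}, 63(4):512--530, 2001.

\bibitem{KPRT97}
P.~N. Klein, S.~A. Plotkin, S.~Rao, and \'E.~Tardos.
Approximation algorithms for Steiner and directed multicuts.
\emph{J. Algorithms}, 22(2):241--269, 1997.

\bibitem{MRSSS11}
S.~Mishra, V.~Raman, S.~Saurabh, S.~Sikdar, and C.~R. Subramanian.
The complexity of K\"onig subgraph problems and above-guarantee vertex cover.
\emph{Algorithmica}, 61(4):857--881, 2011.

\bibitem{NT75}
G.~L. Nemhauser and L.~E. Trotter.
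Vertex packings: structural properties and algorithms.
\emph{Math. Program.}, 8:232--248, 1975.

\bibitem{PPR21}
M.~Pilipczuk, M.~Pilipczuk, and P.~Rz\k{a}\.zewski.
Quasi-polynomial-time algorithm for independent set in $P_t$-free graphs via shrinking the space of induced paths.
In \emph{SOSA}, 2021.

\bibitem{Schrijver86}
A.~Schrijver.
\emph{Theory of Linear and Integer Programming}.
Wiley, 1986.

\bibitem{Shi26}
Y.~Shi.
Integer programming parametrized by imbalanced circuit packing.
arXiv:2611.11046, 2026.

\end{thebibliography}
\end{document}
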